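# Complemented subspaces of Plichko spaces need not be Plichko

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the complemented subspace problem for Plichko spaces in ZFC. There is a Banach space of density ℵ₂ with a 1-norming Markushevich basis and a norm-one projection whose range has no projectional skeleton. In density ℵ₁, a 1-Plichko space can have such a projection of norm at most 1+ε. We also construct a retract of a Valdivia compact space that is not Valdivia. All three cardinals are optimal.

## 1. Introduction

Banach spaces are real. A space $X$ is *Plichko* (*1-Plichko*) if there are a linearly dense set $S\subset X$ and a norming (1-norming) subspace of $X^*$ whose members are each nonzero on only countably many points of $S$. A Markushevich basis is *(1-)norming* if its functionals span a (1-)norming subspace. A space with such a basis is (1-)Plichko. A compact space is *Valdivia* if it embeds in a cube $[0,1]^I$ so that its countably supported points are dense in it.

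We consider three problems.

1. Is every complemented subspace of a Plichko space Plichko? This belongs to the heredity questions of Kalenda [Ka, §4.5]. Hájek and Russo [HR, Problem 6.9] single it out as the most important case of the heredity problem for Plichko spaces.
2. Does a complemented subspace of a space with a norming Markushevich basis have such a basis [HR, Problem 6.12]?
3. Is every retract of a Valdivia compact space Valdivia [KM]?

**Previous results.** Kalenda showed that a complemented subspace of a 1-Plichko space can fail the isometric property of being 1-Plichko [Ka, §§4.5, 5.2]. Kubiś [Ku1] found a non-Plichko subspace of a Plichko space, but it is not complemented. Ferrer, Koszmider and Kubiś [FKK] showed that a continuous directed family of complemented separable subspaces need not yield a projectional skeleton.

On the positive side, every 1-complemented subspace of a 1-Plichko space of density ℵ₁ is 1-Plichko [Ku1, Theorem 6.3]. Every retract of weight at most ℵ₁ of a Valdivia compact space is Valdivia [KM, Theorem 4.4].

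We answer all three questions negatively. Every Plichko space has a projectional skeleton, and having one is an isomorphic invariant.

**Theorem A.** *There are a Banach space $X$ of density ℵ₂ with a 1-norming Markushevich basis and a norm-one projection on $X$ whose range has no projectional skeleton. In particular, the range is not Plichko and has no norming Markushevich basis.*

**Theorem B.** *For every $\varepsilon>0$ there are a 1-Plichko Asplund space $X$ of density ℵ₁ and a projection on $X$ of norm at most $1+\varepsilon$ whose range has no projectional skeleton.*

**Theorem C.** *There are a zero-dimensional Valdivia compact space $K$ of weight ℵ₂ and a retract $L$ of $K$ such that $C(L)$ has no 1-projectional skeleton. In particular, $L$ is not Valdivia and has no retractional skeleton.*

By the positive results above, ℵ₂ cannot be lowered in Theorems A and C, and $\varepsilon$ cannot be $0$ in Theorem B. As a by-product, Theorem A also answers the last question of [Cu], on 1-projectional skeletons.

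**Method.** The key idea of Cúth's paper [Cu], which develops an argument of Valdivia, is that a skeleton must preserve many closed sets simultaneously, along a closed cofinal set of indices. We turn this into an obstruction. Given a space $E$ with ℵ₁ distinguished subspaces, we build a space whose skeletons would produce a simultaneous skeleton for those subspaces (§3). We then exhibit a family with no simultaneous skeleton (§4). Theorems B and C use the same closing-off method directly.

The use of strong colourings to restrict operators goes back to Shelah and Steprāns [SS]. Our norm-growth arguments are in the spirit of Ditor [Di]. The basis in §4 resembles the one for adequate compacta in [HRST].

## 2. Skeletons

A *projectional skeleton* on $Z$ is a family $(P_s)_{s\in\Gamma}$ of bounded projections with separable ranges covering $Z$. Here $\Gamma$ is a directed poset in which increasing sequences have suprema, and:

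- $P_sP_t=P_tP_s=P_s$ for $s\le t$;
- $P_{\sup s_n}Z=\overline{\bigcup_nP_{s_n}Z}$ for increasing $(s_n)$.

It is a *1-projectional skeleton* if all $\|P_s\|\le1$. Its *induced subspace* is $D=\bigcup_sP_s^*Z^*$. A *club* is a cofinal subset of $\Gamma$ closed under suprema of increasing sequences. Countable intersections of clubs are clubs.

We use these facts from [Ku2] and [KM].

- After restriction to a club, $M=\sup_s\|P_s\|$ is finite, and $P_{s_n}\to P_{\sup s_n}$ pointwise for increasing $(s_n)$. We always assume this.
- A space is 1-Plichko if and only if it has a commutative 1-projectional skeleton.
- Valdivia compacta have retractional skeletons. A retractional skeleton on $L$ gives a 1-projectional skeleton on $C(L)$.

We also use that a continuous map from $\omega_1$, or from a club of $\omega_1$, into a metric space is eventually constant.

The next lemma is the Banach space form of [Cu, Proposition 3.1]. We include its proof.

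**Lemma 1 (Cúth).** *If $W\subset Z$ is $\sigma(Z,D)$-closed, then $\{s:P_sW\subset W\}$ is a club.*

*Proof.* Closedness follows from pointwise convergence, since $W$ is norm closed.

Call an open ball $V$ *good* if it lies in a basic $\sigma(Z,D)$-open set disjoint from $W$, and fix such a set $O_V$. Given $s_0$, choose an increasing sequence $(s_n)$ and countable dense sets $C_n\subset P_{s_n}Z$ as follows. For each good ball $V$ with centre in $C_n$ and rational radius, $P_{s_{n+1}}^*$ fixes the finitely many functionals defining $O_V$.

Let $t=\sup s_n$. Suppose that $w\in W$ and $P_tw\notin W$. Then $P_tw$ lies in a good ball $V$ with rational radius and centre in $\bigcup C_n$. The functionals defining $O_V$ agree at $w$ and $P_tw$. Hence $w\in O_V$, a contradiction. ∎

**Lemma 2.** *Let $(Z_A)$ be an increasing family of separable closed subspaces covering $Z$, indexed by a directed poset in which increasing sequences have suprema. Suppose that $Z_{\sup A_n}=\overline{\bigcup Z_{A_n}}$ for such sequences. Then the pairs $(s,A)$ with $P_sZ=Z_A$ form a club in the product order.*

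*Proof.* Closedness is clear. Every separable subspace lies in a member of each family. So above any pair we can choose increasing sequences with $P_{s_n}Z\subset Z_{A_n}\subset P_{s_{n+1}}Z$ and take suprema. ∎

## 3. Forcing a skeleton to be simultaneous

Since $\aleph_2\le2^{\aleph_1}$, there is an algebra $\mathfrak B$ of subsets of $\omega_2$ that has size ℵ₁ and separates points. Fix one.

We use Shelah's ZFC theorem $\mathrm{Pr}_1(\aleph_2,\aleph_2,\aleph_2,\aleph_0)$ [Sh, Theorem 1.1]:

> There is $d:[\omega_2]^2\to\omega_2$ such that, for every colour $i$, every family of ℵ₂ pairwise disjoint nonempty finite subsets of $\omega_2$ has distinct members $u,u'$ with $d\{\eta,\eta'\}=i$ for all $\eta\in u$, $\eta'\in u'$.

For a colouring $c$ of pairs, a set is *$a$-homogeneous* if all its pairs have colour $a$. Singletons are $a$-homogeneous for every $a$. The following is a standard variation on Shelah's theorem.

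**Lemma 3.** *Let $0<|\Lambda|\le\aleph_1$. There is $c:[\omega_2]^2\to\Lambda$ with this property. If $a,b\in\Lambda$ and the ordinals $\eta_\tau,\zeta_\tau<\omega_2$ $(\tau<\omega_2)$ are all distinct, then for some infinite $T$ the set $\{\eta_\tau:\tau\in T\}$ is $a$-homogeneous and $\{\zeta_\tau:\tau\in T\}$ is $b$-homogeneous.*

*In particular, every set of size ℵ₂ has an infinite $a$-homogeneous subset.*

*Proof.* Composing with a surjection, let $d$ take values in $\mathfrak B\times\Lambda\times\Lambda$. If $d\{\eta,\eta'\}=(B,a,b)$, put $c\{\eta,\eta'\}=a$ when $\min(\eta,\eta')\in B$, and $c\{\eta,\eta'\}=b$ otherwise.

Passing to ℵ₂ indices, we may assume that a single $B\in\mathfrak B$ contains all $\eta_\tau$ and no $\zeta_\tau$. Join $\tau$ to $\tau'$ if $d$ is constantly $(B,a,b)$ between $\{\eta_\tau,\zeta_\tau\}$ and $\{\eta_{\tau'},\zeta_{\tau'}\}$. This graph has no independent set of size ℵ₂. By the Erdős–Dushnik–Miller theorem $\omega_2\to(\omega_2,\omega)^2$, it has an infinite clique $T$. ∎

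Let $E$ be a Banach space with seminorms $p_a\le\|\cdot\|$, $a\in\Lambda$, where $|\Lambda|\le\aleph_1$. Assume that both the zero seminorm and the norm occur among them. Put $N_a=\ker p_a$, and fix $c$ as in Lemma 3.

Let $Z(E)$ be the completion of the finitely supported functions $z:\omega_2\to E$ under
$$\|z\|=\sup\Big\{\sum_{\eta\in G}p_a(z(\eta)):\ a\in\Lambda,\ G\text{ finite and }a\text{-homogeneous}\Big\}.$$
Restrictions to finite sets of coordinates are contractive and converge pointwise to the identity. Hence each $z\in Z(E)$ is determined by its coordinates $z(\eta)$. Write $y\otimes e_\eta$ for the function equal to $y$ at $\eta$ and zero elsewhere. The map $y\mapsto y\otimes e_\eta$ is an isometry.

Call a skeleton on $E$ *simultaneous* if, for each $a$, the inclusion $P_sN_a\subset N_a$ holds on a club of indices $s$.

**Proposition 4.** *Suppose that a set $\Phi\subset\operatorname{Ball}(E^*)$ of size at most ℵ₁ separates the points of $E$. If $Z(E)$ has a projectional skeleton, then $E$ has a simultaneous one.*

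*Proof.* Let $(P_s)$ be a skeleton on $Z=Z(E)$, with bound $M$ and induced subspace $D$. Put $\sigma=\sigma(Z,D)$.

The $\sigma$-closure of $\operatorname{Ball}(Z)$ lies in $M\operatorname{Ball}(Z)$. Indeed, if $z$ is in this closure and $P_sz=z$, then $|z^*(z)|=|(P_s^*z^*)(z)|\le M\|z^*\|$ for all $z^*$.

Let $W(\eta,a)$ be the $\sigma$-closure of $\operatorname{Ball}(N_a)\otimes e_\eta$. Suppose that distinct $\eta_1,\dots,\eta_n$ form an $a$-homogeneous set. For $y_k\in\operatorname{Ball}(N_a)$ we have $\|\sum y_k\otimes e_{\eta_k}\|\le1$. This is because colour $a$ contributes nothing, while a homogeneous set of another colour contains at most one $\eta_k$. Taking closures gives
$$\Big\|\sum_{k\le n}\theta_kz_k\Big\|\le M\qquad\big(z_k\in W(\eta_k,a),\ \theta_k=\pm1\big).\tag{1}$$
If also distinct $\zeta_1,\dots,\zeta_n$ form a $b$-homogeneous set, averaging over signs gives
$$\sum_kp_b(z_k(\zeta_k))\le\mathbb E_\theta\sum_kp_b\Big(\sum_l\theta_lz_l(\zeta_k)\Big)\le M.\tag{2}$$

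*Claim: there is $\eta$ such that $W(\eta,a)\subset N_a\otimes e_\eta$ for every $a$.*

Otherwise choose $z_\eta\in W(\eta,a_\eta)\setminus(N_{a_\eta}\otimes e_\eta)$ for every $\eta$. There are a set $S$ of size ℵ₂, a colour $a$ and $r>0$ such that $a_\eta=a$ on $S$ and one of the following holds:

(i) $p_a(z_\eta(\eta))>r$ for all $\eta\in S$;

(ii) for a fixed $\varphi\in\Phi$ and all $\eta\in S$, there is $\zeta_\eta\ne\eta$ with $|\varphi(z_\eta(\zeta_\eta))|>r$.

In case (i), take an infinite $a$-homogeneous subset of $S$. Then (2), with $\zeta_k=\eta_k$ and $b=a$, gives $nr\le M$ for all $n$, which is impossible.

In case (ii), suppose first that $\zeta_\eta$ has the same value $\zeta$ for ℵ₂ many $\eta$. Take an infinite $a$-homogeneous set of such $\eta$. Applying the functional $z\mapsto\varphi(z(\zeta))$ in (1), with suitable signs, again gives $nr\le M$ for all $n$.

Otherwise we can recursively select ℵ₂ pairwise disjoint pairs $\{\eta,\zeta_\eta\}$. Apply Lemma 3 with $a$ and a colour $b$ for which $p_b$ is the norm. Now (2) gives the same contradiction. The claim follows.

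Fix $\eta$ as in the claim. By Lemma 1, for each $a$ there is a club of indices $s$ with $P_sW(\eta,a)\subset W(\eta,a)$. These $P_s$ preserve $N_a\otimes e_\eta$. For the zero seminorm, this gives a club on which the skeleton restricts to a skeleton on $E\otimes e_\eta$. The restricted skeleton is simultaneous. ∎

## 4. Proof of Theorem A

Let $\mathbb F$ be the set of finite subsets of $\omega_1$. Identifying sets with their characteristic functions, define the compact space
$$H=\{(x,m)\in2^{\omega_1}\times2^{\mathbb F}:\ F\in m\Rightarrow x=F\}.$$
It consists of the points $(x,\emptyset)$ and the isolated points $\hat F=(F,\{F\})$. Put $\mathbf 1=(\omega_1,\emptyset)$ and $U_\gamma=\{(x,m)\in H:\gamma\in x\}$. The sets $U_\gamma$ are clopen, and their intersection is $\{\mathbf 1\}$.

Let $\Omega=H^{\omega_2}$ and $E=C(\Omega)$. For $\gamma<\omega_1$ and $B\in\mathfrak B$, put
$$\Omega(\gamma,B)=\{\xi:\xi_j\in U_\gamma\text{ for all }j\in B\},\qquad p_{\gamma,B}(f)=\sup_{\Omega(\gamma,B)}|f|.$$
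We use these seminorms together with the zero seminorm. The choice $B=\emptyset$ gives the norm.

The space $H$ has a dense set of size ℵ₁. The finitely valued $\mathfrak B$-measurable maps from $\omega_2$ into that set form a dense subset of $\Omega$ of size ℵ₁. Thus Proposition 4 applies to $E$.

**Proposition 5.** *$E$ has no simultaneous skeleton. Hence $Z(E)$ has no projectional skeleton.*

*Proof.* Suppose that $(P_s)$ is a simultaneous skeleton, with bound $M$ and induced subspace $D$. For $\delta<\omega_2$ put
$$\Omega_\delta=\{\xi:\xi_j=\mathbf 1\text{ for all }j\ge\delta\}.$$
Let $I_\delta$ be the space of functions vanishing on $\Omega_\delta$. Let $E_\delta$ be the space of functions depending only on the entries $\xi_j$, $j<\delta$. Restriction maps $E_\delta$ isometrically onto $C(\Omega_\delta)$.

*Step 1. Every measure $\psi\in D$ is supported on some $\Omega_\delta$.*

Choose an increasing sequence $(s_\tau)_{\tau<\omega_1}$, taking suprema at limits, with $P_{s_0}^*\psi=\psi$. There are only ℵ₁ seminorms, and countable intersections of clubs are clubs. So we can arrange that, for each $a$, the projection $P_{s_{\tau+1}}$ preserves $N_a$ for all large $\tau$.

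For $f\in E$ the map $\tau\mapsto P_{s_\tau}f$ is continuous, so it has an eventual value $Tf$. Then $TN_a\subset N_a$ for all $a$, and $\psi(Tf)=\psi(f)$. Each $P_{s_\tau}$ has separable range, so $TE\subset E_\delta$ for some $\delta<\omega_2$.

Fix $j\ge\delta$ and $\gamma<\omega_1$, and let $f$ vanish on $\{\xi:\xi_j\in U_\gamma\}$. For finite $J\subset\delta$, choose $B\in\mathfrak B$ containing $j$ and disjoint from $J$. Then $f\in N_{\gamma,B}$, so $Tf\in N_{\gamma,B}$. In particular, $Tf$ vanishes at every point equal to $\mathbf 1$ outside $J$.

As $J$ varies, these points are dense in $\Omega_\delta$. Hence $Tf=0$ and $\psi(f)=0$. Thus $\psi$ is supported on $\{\xi:\xi_j\in U_\gamma\}$ for all such $j$ and $\gamma$, and therefore on $\Omega_\delta$.

*Step 2. For arbitrarily large $\delta<\omega_2$, the space $I_\delta$ is $\sigma(E,D)$-closed.*

Let $D_\delta$ consist of the members of $D\cap\operatorname{Ball}(E^*)$ supported on $\Omega_\delta$. The space $D$ is $M$-norming and each $E_\beta$ has density at most ℵ₁. By Step 1, above any given ordinal below $\omega_2$ there are $\beta_0<\beta_1<\cdots$ with
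$$\|f\|\le M\sup\{|\psi(f)|:\psi\in D_{\beta_{n+1}}\}\qquad(f\in E_{\beta_n}).$$
Let $\delta=\sup\beta_n$. Since $\bigcup E_{\beta_n}$ is dense in $E_\delta$, the same inequality holds on $E_\delta$ with $D_\delta$.

Suppose that $D_\delta$ annihilates $f\in E$. It then annihilates the function $g\in E_\delta$ that agrees with $f$ on $\Omega_\delta$, so $g=0$. Hence $I_\delta$ is exactly the common kernel of $D_\delta$.

*Step 3. The contradiction.*

Choose $\delta_0<\delta_1<\cdots$ as in Step 2. By Lemma 1 there is a club $\Gamma'$ of indices whose projections preserve every $I_{\delta_k}$.

For $\alpha<\omega_1$, let $E^\alpha$ consist of the functions that depend, in each factor $H$, only on the coordinates $\gamma<\alpha$ and $F\subset\alpha$. Every separable subspace of $E$ lies in some $E^\alpha$. Alternating as in Lemma 2, we find $s\in\Gamma'$ and a countable limit ordinal $\alpha$ such that $P=P_s$ satisfies:

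- $PE\subset E^\alpha$;
- $PE$ contains the indicator of $\{\xi:\xi_{\delta_k}=\hat F\}$ for every $k$ and every finite $F\subset\alpha$.

Put $m_k=\sup\{\|P^*\mathrm{ev}_\xi\|:\xi\in\Omega_{\delta_k}\}\le M$, where $\mathrm{ev}_\xi$ is evaluation at $\xi$.

Fix $\xi\in\Omega_{\delta_k}$ and let $\mu=P^*\mathrm{ev}_\xi$. Since $P$ preserves $I_{\delta_k}$, the measure $\mu$ is supported on $\Omega_{\delta_k}$. This set lies in the clopen set $V=\{\zeta:\zeta_{\delta_k}\in U_\alpha\}$.

Take finite sets $F_n$ strictly increasing to $\alpha$. Obtain $\xi^n\in\Omega_{\delta_{k+1}}$ from $\xi$ by changing its entry at $\delta_k$ to $\hat F_n$. We have $\hat F_n\to(\alpha,\emptyset)$, and functions in $E^\alpha$ do not distinguish this entry from $\mathbf 1$. Hence $\mu_n=P^*\mathrm{ev}_{\xi^n}$ converges weak* to $\mu$, and
$$\liminf_n|\mu_n|(V)\ge\|\mu\|.$$
On the other hand, $\mu_n$ gives mass $1$ to $\{\zeta:\zeta_{\delta_k}=\hat F_n\}$, because $P$ fixes the indicator of this set. The set is disjoint from $V$. Therefore $\liminf\|\mu_n\|\ge\|\mu\|+1$.

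It follows that $m_{k+1}\ge m_k+1$ for all $k$, contradicting $m_k\le M$. ∎

**The ambient space.** Add an isolated point $o$ to $H$ to obtain $H^+$. Put $\Omega^+=(H^+)^{\omega_2}$ and $E^+=C(\Omega^+)$. Define $\Omega^+(\gamma,B)$ and the seminorms on $E^+$ as before, with $U_\gamma\cup\{o\}$ in place of $U_\gamma$. Let $X=Z(E^+)$, using the same colouring. Its density is ℵ₂.

Replacing every entry $o$ by $\mathbf 1$ gives a retraction $\Omega^+\to\Omega$ that maps $\Omega^+(\gamma,B)$ onto $\Omega(\gamma,B)$. Composition with it gives an operator $E\to E^+$, and restriction gives a left inverse. Both are contractive for every seminorm. Applying them coordinatewise identifies $Z(E)$ isometrically with a 1-complemented subspace of $X$.

It remains to find a 1-norming Markushevich basis of $X$. Order $H$ by inclusion in both components, make $o$ the least element of $H^+$, and order $\Omega^+$ coordinatewise. Call $o$, $(F,\emptyset)$ and $\hat F$, for $F\in\mathbb F$, the *finite* elements of $H^+$. Call $q\in\Omega^+$ *finite* if all its entries are finite and all but finitely many equal $o$.

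A finite point has only finitely many predecessors, all of them finite. The finite points lying in $\Omega^+(\gamma,B)$ are dense in that set.

For finite $q$, let $b_q$ be the indicator of the clopen set $\{\xi:\xi\ge q\}$. These functions include $1$ and separate points. The product of two of them is zero or another such function. By Stone–Weierstrass, their span is dense in $E^+$.

Define functionals $b_q^*$ recursively by
$$\mathrm{ev}_q=\sum_{q'\le q}b_{q'}^*.$$
By induction, $(b_q,b_q^*)$ is biorthogonal, and the $b_q^*$ have the same span as the evaluations at finite points.

The vectors $b_q\otimes e_\eta$ are therefore linearly dense in $X$, with biorthogonal functionals $z\mapsto b_q^*(z(\eta))$. The span of these functionals contains every functional
$$z\mapsto\sum_{\eta\in G}\pm z(\eta)(q_\eta),$$
where $G$ is finite and $(\gamma,B)$-homogeneous and the $q_\eta\in\Omega^+(\gamma,B)$ are finite. Such functionals have norm at most one, and their supremum at $z$ is $\|z\|$. So the system is a 1-norming Markushevich basis. Theorem A is proved. ∎

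## 5. Proof of Theorem B

### The spaces

We may assume $\varepsilon\le1$. Put $v(n)=\sqrt{1+\varepsilon n}$. We work in the Banach space of functions $f:\mathbb F\to\mathbb R$ with
$$\|f\|=\sup_{s\in\mathbb F}|f(s)|/v(|s|)<\infty.$$
For clopen $U\subset[0,\omega_1]$, put $h_U(s)=1$ if $s\cap U\ne\emptyset$, and $h_U(s)=0$ otherwise.

Let $\mathcal A$ be the unital algebra generated by all $h_U$. For $\gamma<\omega_1$, let $\mathcal B_\gamma$ be the unital algebra generated by those with $U\subset[0,\gamma]$. It has countable dimension. Put
$$\mathcal B=\bigcup_{\gamma<\omega_1}\mathcal B_\gamma,\qquad X=\overline{\mathcal A},\qquad Y=\overline{\mathcal B},\qquad Y_\delta=\overline{\bigcup_{\gamma<\delta}\mathcal B_\gamma},$$
where $\delta$ ranges over countable limit ordinals.

*$X$ is 1-Plichko.* Let $r_\alpha(\xi)=\min(\xi,\alpha)$ and $R_\alpha f(s)=f(r_\alpha[s])$. We have $R_\alpha h_U=h_{r_\alpha^{-1}U}$ and $|r_\alpha[s]|\le|s|$. Thus the $R_\alpha$, $\alpha<\omega_1$, are contractive projections on $X$ with separable ranges, and $R_\alpha R_\beta=R_{\min(\alpha,\beta)}$.

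For fixed $U$, the map $\alpha\mapsto r_\alpha^{-1}U$ is locally constant on $[0,\omega_1]$. Hence, for $f\in X$, the map $\alpha\mapsto R_\alpha f$ is continuous and eventually equal to $f$. So $(R_\alpha)$ is a commutative 1-projectional skeleton.

*$Y$ is $(1+\varepsilon)$-complemented.* For $f\in\mathcal A$, let $Qf(s)$ be the eventual value of $f(s\cup\{\alpha\})$ as $\alpha\to\omega_1$. This is an algebra homomorphism. It fixes $h_U$ if $\omega_1\notin U$ and sends it to $1$ otherwise. Also $|Qf(s)|\le v(|s|+1)\|f\|$. So $Q$ extends to a projection onto $Y$ of norm at most $1+\varepsilon$.

*$X$ is Asplund.* For $f\in\mathcal A$ and $n\ge0$, the function $(\xi_1,\dots,\xi_n)\mapsto f(\{\xi_1,\dots,\xi_n\})$ extends to some $f_n\in C([0,\omega_1]^n)$. The map $f\mapsto(f_n/v(n))_n$ embeds $X$ isometrically in the $c_0$-sum of these spaces. That sum is Asplund because the compacta are scattered.

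### The dual of $Y$

Let $\ell$ be the space of $\mu:\mathbb F\to\mathbb R$ with $\|\mu\|=\sum_s|\mu(s)|v(|s|)<\infty$. It acts on $Y$ by $\langle\mu,f\rangle=\sum_s\mu(s)f(s)$. Write $e_s$ for the indicator of $\{s\}$. Let $\ell(\beta)$ consist of the elements supported on subsets of $\beta$, and let $\mu{\restriction}\beta$ be the part of $\mu$ supported there.

If $\mu$ annihilates $\mathcal B_\gamma$, then
$$\sum\{\mu(s):s\cap[0,\gamma]=u\}=0\qquad(u\subset[0,\gamma]\text{ finite}).$$
Indeed, the indicator of this set of $s$ is a countable product of functions $h_U$ or $1-h_U$ from $\mathcal B_\gamma$, and dominated convergence applies. Letting $\gamma$ increase where necessary, we obtain:

**(D1)** $\mathcal B_\gamma$ separates the points of $\ell(\gamma+1)$, the space $Y_\delta$ separates those of $\ell(\delta)$, and $Y$ separates those of $\ell$.

For $f\in\mathcal B$ we have $f_n(\xi)=f(\{\xi_1,\dots,\xi_n\}\setminus\{\omega_1\})$. Radon measures on scattered compacta are atomic. So Hahn–Banach and the embedding above represent each $y^*\in Y^*$ by some $\mu\in\ell$ with $\|\mu\|\le\|y^*\|$. Together with (D1), this gives $Y^*=\ell$ isometrically.

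**(D2)** The subspace $\ell(\delta+1)$ is weak* closed. On it, the map $\mu\mapsto\langle\mu{\restriction}(\gamma+1),f\rangle$ is weak* continuous for $\gamma<\delta$ and $f\in\mathcal B$.

Indeed, $\ell(\delta+1)$ is the annihilator of the functions $gh_{(\delta,\beta]}$, where $g\in\mathcal B$ and $\delta<\beta<\omega_1$. On this subspace, the map in question is evaluation at $f(1-h_{(\gamma,\delta]})$.

Finally, define $J_\alpha:\ell\to\ell$ by $J_\alpha e_s=e_{s\cup\{\alpha\}}$. Then $\|J_\alpha\|\le2$, and $\|J_\alpha\mu\|\ge\|\mu\|$ for $\mu\in\ell(\alpha)$.

### $Y$ has no skeleton

Suppose it has one. Applying Lemma 2 recursively gives a club $C\subset\omega_1$ of limit ordinals and a skeleton $(P_\delta)_{\delta\in C}$ with $P_\delta Y=Y_\delta$ and $\|P_\delta\|\le M$. We shrink $C$ several times.

*Step 1. There is an operator $A$ on $\ell$ with $\|A\|\le M$ such that, after shrinking $C$,*
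$$A\mu\in\ell(\delta),\qquad P_\delta^*\mu=A\mu+J_\delta(\mu-A\mu)\qquad(\delta\in C,\ \mu\in\ell(\delta)).\tag{3}$$

Elements of $\ell$ have countable support. By closing off, we may assume that $P_\alpha^*e_s\in\ell(\delta)$ whenever $\alpha<\delta$ lie in $C$ and $s\subset\alpha$.

At a limit point $\delta$ of $C$, we have $P_\alpha^*e_s\to P_\delta^*e_s$ weak* as $\alpha\uparrow\delta$ in $C$. By (D2), $P_\delta^*e_s\in\ell(\delta+1)$ for $s\subset\delta$. Replace $C$ by its set of limit points.

Fix $s$, $\gamma$ and $f\in\mathcal B_\gamma$. By (D2), the function
$$\delta\mapsto\langle(P_\delta^*e_s){\restriction}(\gamma+1),f\rangle$$
is continuous on a tail of $C$, so it is eventually constant. Since $\mathcal B_\gamma$ has countable dimension, (D1) shows that $(P_\delta^*e_s){\restriction}(\gamma+1)$ is eventually constant.

Let $(Ae_s)(u)$ be the eventual value of $(P_\delta^*e_s)(u)$. Then $\|Ae_s\|\le M\|e_s\|$, so $A$ extends to an operator of norm at most $M$. Closing off again, we may assume that
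$$(P_\delta^*e_s){\restriction}\delta=Ae_s\qquad(\delta\in C,\ s\subset\delta).$$
Thus $P_\delta^*e_s=Ae_s+J_\delta\lambda$ for some $\lambda\in\ell(\delta)$. On $Y_\delta$, the functional $P_\delta^*e_s$ agrees with $e_s$, and $J_\delta\lambda$ agrees with $\lambda$. By (D1), $\lambda=e_s-Ae_s$. This proves (3).

*Step 2. Put $\Delta_\alpha=A(J_\alpha-I)$. After shrinking $C$,*
$$\|Ae_{s\cup\{\alpha\}}\|=\|Ae_s\|+\|\Delta_\alpha e_s\|\qquad(\alpha\in C,\ s\subset\alpha).\tag{4}$$

Fix $s$, $\gamma$ and $f\in\mathcal B_\gamma$, and put
$$\phi(\alpha)=\langle(\Delta_\alpha e_s){\restriction}(\gamma+1),f\rangle.$$
Let $\delta\in C$ lie above $s$ and $\gamma$. As $\alpha\uparrow\delta$, we have $e_{s\cup\{\alpha\}}\to e_s$ pointwise on $Y_\delta$. Hence $P_\delta^*e_{s\cup\{\alpha\}}\to P_\delta^*e_s$ weak*. By (3) and (D2), $\phi(\alpha)\to0$ as $\alpha\uparrow\delta$.

An uncountable set on which $|\phi|\ge1/n$ would accumulate at such a $\delta$. So $\phi$ is eventually zero. As in Step 1, it follows that $(\Delta_\alpha e_s){\restriction}(\gamma+1)=0$ for all large $\alpha$.

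By closing off, we may assume that $(\Delta_\alpha e_s){\restriction}\alpha=0$ for $\alpha\in C$ and $s\subset\alpha$. Since $Ae_s\in\ell(\alpha)$, the elements $Ae_s$ and $\Delta_\alpha e_s$ have disjoint supports. This proves (4).

*Step 3. For $\alpha\in C$ and $\mu\in\ell(\alpha)$,*
$$\|\mu\|\le\|\Delta_\alpha\mu\|+(1+3M)\|A\mu\|.\tag{5}$$

Put $\lambda=\mu-A\mu$ and $\nu=P_\alpha^*\mu$. By (3),
$$\nu=A\mu+J_\alpha\lambda=\mu+(J_\alpha-I)\lambda.$$
For $\delta>\alpha$ in $C$ we have $\nu\in\ell(\delta)$ and $P_\delta^*\nu=\nu$. Restricting (3) to subsets of $\delta$ gives $A\nu=\nu$.

But $A\nu=A\mu+\Delta_\alpha\lambda$. Hence $J_\alpha\lambda=\Delta_\alpha\lambda$. Since $\|\Delta_\alpha\|\le3M$,
$$\|\lambda\|\le\|J_\alpha\lambda\|\le\|\Delta_\alpha\mu\|+3M\|A\mu\|.$$
This proves (5).

*Step 4. The contradiction.*

Given $s\in\mathbb F$, choose $\beta<\alpha$ in $C$ above $s$, and let $t=s\cup\{\beta\}$. Apply (5) to $\mu=e_t-e_s$, for which $A\mu=\Delta_\beta e_s$:
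$$2\le\|\Delta_\alpha e_t\|+\|\Delta_\alpha e_s\|+(1+3M)\|\Delta_\beta e_s\|.$$
One of the three norms is at least $r=2/(3M+3)$. By (4), there is $s'$ with $|s'|\le|s|+2$ and $\|Ae_{s'}\|\ge\|Ae_s\|+r$.

Iterating from $\emptyset$, we obtain sets $s_k$ with $|s_k|\le2k$ and
$$kr\le\|Ae_{s_k}\|\le M\sqrt{1+2\varepsilon k}.$$
This fails for large $k$. Theorem B is proved. ∎

## 6. Proof of Theorem C

Let $K$ consist of all pairs $(\preceq,m)$ such that:

- $\preceq$ is a reflexive linear order on some subset of $\omega_2$;
- $m$ is a family of finite initial segments of $\preceq$.

Regard $K$ as a subset of $2^{\omega_2\times\omega_2}\times2^{[\omega_2]^{<\omega}}$. Its coordinate functions are the indicator $c_{ij}$ of $i\preceq j$ and the indicator $m_F$ of $F\in m$. The domain of the order is $\{i:c_{ii}=1\}$.

Any failure of the defining conditions is witnessed by finitely many coordinates, so $K$ is closed. Restricting the order to a finite set $F$, and keeping the members of $m$ contained in $F$, gives a finitely supported point of $K$. These restrictions converge to the original point. Hence $K$ is Valdivia.

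Let $L$ be the closed set of points whose order has domain $\omega_2$. Define $\rho:K\to L$ by keeping $m$ and placing the missing ordinals above the domain, in their usual order. Each coordinate of $\rho(z)$ depends on at most three coordinates of $z$. So $\rho$ is a continuous retraction.

For countably infinite $A\subset\omega_2$, let $Y_A\subset C(L)$ be the closed unital algebra generated by the $c_{ij}$ with $i,j\in A$ and the $m_F$ with $F\subset A$.

*Claim: if $P$ is a norm-one projection of $C(L)$ onto $Y_A$, then $Pc_{ij}=1$ for $i\in A$ and $j\notin A$.*

Since $P1=1$ and $\|P\|=1$, the operator $P$ is positive. For finite $F$ with $i\in F\subset A$, we have $m_F\le c_{ij}\le1$ on $L$. Hence $m_F\le Pc_{ij}\le1$.

Fix $z\in L$ and finite sets $F_n\ni i$ strictly increasing to $A$. Obtain $z_n\in L$ by restricting $z$ to $F_n$, adding $F_n$ to the family of initial segments, and applying $\rho$. Then $m_{F_n}(z_n)=1$, so $Pc_{ij}(z_n)=1$.

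Each generator of $Y_A$ eventually has the same value at $z_n$ as at $z$. Therefore $g(z_n)\to g(z)$ for all $g\in Y_A$. In particular $Pc_{ij}(z)=1$, proving the claim.

Suppose that $(P_s)$ is a 1-projectional skeleton on $C(L)$, and fix an index $s$. By Lemma 2, the sets $A$ with $Y_A=P_tC(L)$ for some $t\ge s$ cover $\omega_2$. For each such $A$, the claim gives
$$P_sc_{ij}=P_sP_tc_{ij}=P_s1\qquad(i\in A,\ j\notin A).$$
We may choose $s$ so that $P_s1=1$.

A chain of countable sets has union of size at most ℵ₁. So two of these sets, $A$ and $A'$, are incomparable. Take $i\in A\setminus A'$ and $j\in A'\setminus A$. Then $P_sc_{ij}=P_sc_{ji}=1$, although $c_{ij}+c_{ji}=1$ on $L$. This is a contradiction.

The weights of $K$ and $L$ are at most ℵ₂, and by [KM, Theorem 4.4] they cannot be smaller. Theorem C is proved. ∎

## References

- [Cu] M. Cúth, *Simultaneous projectional skeletons*, J. Math. Anal. Appl. 411 (2014), 19–29; arXiv:1305.1438.
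- [Di] S. Z. Ditor, *Averaging operators in C(S) and lower semicontinuous sections of continuous maps*, Trans. Amer. Math. Soc. 175 (1973).
- [FKK] J. Ferrer, P. Koszmider, W. Kubiś, *Almost disjoint families of countable sets and separable complementation properties*, arXiv:1209.0199.
- [HR] P. Hájek, T. Russo, *Norming Markushevich bases: recent results and open problems*, arXiv:2402.18442.
- [HRST] P. Hájek, T. Russo, J. Somaglia, S. Todorčević, *An Asplund space with norming Markuševič basis that is not weakly compactly generated*, Adv. Math. 392 (2021).
- [Ka] O. F. K. Kalenda, *Valdivia compact spaces in topology and Banach space theory*, Extracta Math. 15 (2000), 1–85.
- [Ku1] W. Kubiś, *Linearly ordered compacta and Banach spaces with a projectional resolution of the identity*, Topology Appl. 154 (2007); arXiv:math/0602628.
- [Ku2] W. Kubiś, *Banach spaces with projectional skeletons*, J. Math. Anal. Appl. 350 (2009); arXiv:0802.1109.
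- [KM] W. Kubiś, H. Michalewski, *Small Valdivia compact spaces*, Topology Appl. 153 (2006); arXiv:math/0507062.
- [Sh] S. Shelah, *Colouring and non-productivity of ℵ₂-c.c.*, Ann. Pure Appl. Logic 84 (1997); arXiv:math/9609218.
- [SS] S. Shelah, J. Steprāns, *A Banach space on which there are few operators*, Proc. Amer. Math. Soc. 104 (1988).
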